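\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=3cm]{geometry}

\newcommand{\p}{{\mathbb P}}
\newcommand{\e}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}^{d-1}}
\newcommand{\D}{{\mathrm d}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\bu}{{\bs u}}
\newcommand{\bv}{{\bs v}}
\newcommand{\bg}{{\bs g}}
\newcommand{\x}{{\bs x}}
\newcommand{\y}{{\bs y}}
\newcommand{\z}{{\bs z}}
\newcommand{\X}{{\bs X}}
\newcommand{\Y}{{\bs Y}}
\newcommand{\Z}{{\bs Z}}
\newcommand{\G}{{\bs G}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cT}{{\mathcal T}}
\DeclareMathOperator{\sign}{sign}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
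\newtheorem{example}{Example}

\begin{document}

\title{\LARGE\bf Optimal Disambiguation of Halfspaces with a Margin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Halfspaces with margin $\delta$ on the unit ball of $\R^d$ can be learned from a number of observations that does not depend on~$d$. Alon, Hanneke, Holzman and Moran asked whether the points inside the margin can be labeled so that the resulting class has a Vapnik--Chervonenkis (VC) dimension bounded in terms of $\delta$ alone. We show that this is impossible: for every fixed $\delta\in(0,1)$, the smallest attainable VC dimension is of exact order $d/\log d$. In particular, ordinary halfspaces are not optimal. We also determine the order for all margins bounded away from~$1$. Our construction resembles the distributionally robust halfspace depth in letting every direction transport the data in its own way, whereas a transport common to all directions gains nothing. The matching lower bound rests on a sequential transport of a Gaussian direction, whose cost is controlled by the VC dimension.
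\end{abstract}

\section{Introduction}
The standard measure of complexity for a class of sets $\cC$ is the dimension introduced by \cite{vc}. It is the largest size of a finite set $S$ that is \emph{shattered}, meaning that every subset of $S$ is a \emph{trace} $C\cap S$ of some $C\in\cC$. For the halfspaces
\[H_\bu=\{\x\in\R^d:\br{\bu,\x}\geq 0\},\qquad \bu\in\Sph,\]
the VC dimension equals~$d$, and so the sample size needed to learn them grows with~$d$. The situation changes if the data lie in the Euclidean unit ball $B$ and stay at distance $\delta$ from the separating hyperplane. The perceptron then makes at most $\delta^{-2}$ mistakes in any dimension~\citep{novikoff}. One may hope to explain this by a class of small VC dimension that reproduces all such data. We first make this question precise.

\subsection{The disambiguation problem}
Let $d\geq 2$ and $\delta\in(0,1)$. A class $\cC$ of subsets of $B$ is a \emph{$\delta$-disambiguation} if for every $\bu\in\Sph$ and every finite $S\subset B$ there is $C\in\cC$ such that
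\begin{equation}\label{eq:margin}
\br{\bu,\x}>\delta\ \Rightarrow\ \x\in C,\qquad\qquad \br{\bu,\x}<-\delta\ \Rightarrow\ \x\notin C
\end{equation}
for all $\x\in S$. Inside the margin the set $C$ is arbitrary, and no regularity is assumed. We write $V(d,\delta)$ for the smallest VC dimension of a $\delta$-disambiguation. Clearly $1\leq V(d,\delta)\leq d$.

In their theory of partial concept classes, \cite{ahhm} asked whether linear classifiers with a margin have a disambiguation whose VC dimension depends on the margin only. Their class also allows affine hyperplanes, so a lower bound on $V(d,\delta)$ applies to it as well. Negative answers are known when the VC dimension is replaced by one of two larger parameters, the sign-rank~\citep{hhm} or the Littlestone dimension~\citep{bhhlt}. To our knowledge, it has remained open whether $V(d,\delta)$ tends to infinity for every fixed~$\delta$, and also whether it is~$o(d)$.

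\subsection{Proposal}
\cite{im} robustify Tukey's depth by evaluating each halfspace under its own worst-case law in a Wasserstein ball. That is, they replace $\p(H_\bu)$ by
\begin{equation}\label{eq:inner}
\begin{aligned}
\overline p_\delta(\bu|\p)&=\sup_{\p':d_W(\p',\p)\leq\delta}\p'(\br{\bu,\X}\geq 0),\\
\underline p_\delta(\bu|\p)&=\inf_{\p':d_W(\p',\p)\leq\delta}\p'(\br{\bu,\X}> 0),
\end{aligned}
\end{equation}
where $d_W$ is the Wasserstein distance of order one. Two features of their approach have counterparts here. Mass needs to be moved only along~$\bu$, which makes the problem one-dimensional. Moreover, the transport is chosen after the direction, and they show that reversing this order changes the answer.

Condition~\eqref{eq:margin} turns out to say exactly that $\p(C)$ always lies between the two values in~\eqref{eq:inner}. We let each direction $\bu$ move each point by less than $\delta$ along~$\bu$, and we use this freedom to lower the VC dimension. The displacement has about $\log d$ scales, each carrying one part of the description of~$\bu$. This saves a logarithmic factor.

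We then prove that no disambiguation of any kind does better. The two bounds give our main result: for every $\delta_0<1$,
\begin{equation}\label{eq:main}
V(d,\delta)\asymp d\,\min\Big\{1,\frac{\log(2/\delta)}{\log d}\Big\},\qquad d\geq 2,\quad 0<\delta\leq\delta_0,
\end{equation}
where $\asymp$ hides positive constants that depend on $\delta_0$ only. Thus the question of \cite{ahhm} has a negative answer for every margin.

\subsection{Outline}
Section~\ref{sec:robust} relates disambiguations to the problems in~\eqref{eq:inner}. Section~\ref{sec:upper} constructs a class attaining~\eqref{eq:main}, and Section~\ref{sec:lower} gives the lower bound. Consequences are collected in Section~\ref{sec:cons}. Section~\ref{sec:relations} discusses earlier work and the origin of our tools. The proofs are in the Supplementary Materials. Logarithms are natural unless a base is shown, and $\sign 0=1$.

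\section{Robustified halfspaces}\label{sec:robust}
In this section we restate the margin condition in terms of transport, and show that the transport has to depend on the direction.

\subsection{The sandwich property}
\begin{proposition}[Sandwich]\label{prop:sandwich}
For $\bu\in\Sph$ and $C\subseteq B$ the following are equivalent:
\begin{itemize}
\item[(i)] $\underline p_\delta(\bu|\p)\leq\p(C)\leq\overline p_\delta(\bu|\p)$ for every finitely supported law $\p$ on~$B$;
\item[(ii)] condition~\eqref{eq:margin} holds for all $\x\in B$.
\end{itemize}
Both hold if, for some function $\Delta_\bu:B\to[-\delta,\delta]$,
\begin{equation}\label{eq:shift}
C=\{\x\in B:\x+\Delta_\bu(\x)\bu\in H_\bu\}.
\end{equation}
\end{proposition}

Hence any choice of displacements $\Delta_\bu$, $\bu\in\Sph$, yields a $\delta$-disambiguation.

\subsection{A common transport}
The simplest attempt is to move the data once, for example by rounding them to a net, and then to apply all halfspaces. This is the counterpart of the maximin formulation in \citet[Sec.~3.3]{im}, and it gives no improvement.

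\begin{lemma}[Common transport]\label{lem:common}
Let $T:B\to\R^d$ satisfy $\norm{T(\x)-\x}\leq\delta<1$ for all $\x\in B$. Then the class $\{T^{-1}(H_\bu):\bu\in\Sph\}$ has VC dimension~$d$.
\end{lemma}

\section{The upper bound}\label{sec:upper}
Here we choose the displacements in~\eqref{eq:shift}.

\subsection{Two ingredients}
The first ingredient is well known. On a finite set, and at moderate precision, linear functions have a complexity that does not involve~$d$.

\begin{lemma}[Covering]\label{lem:cover}
Let $S\subset B$ have $k$ points and let $\epsilon\in(0,1]$. There is a set $\cT\subset\R^d$ with $|\cT|\leq(2k+1)^{1/\epsilon^2}$ such that every $\bu\in\Sph$ admits $\bv\in\cT$ with $\max_{\x\in S}|\br{\bu-\bv,\x}|\leq\epsilon$.
\end{lemma}

The second is a table of signs in which few rows can strongly disagree with a given pattern, whichever columns are inspected.

\begin{lemma}[Sign table]\label{lem:table}
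Let $\cX$ be a non-empty finite set and $b\geq 1$ an integer. Put $k=16b$ and $L=\lceil 16\log(2|\cX|)\rceil$. There is a map $\omega:\{1,\ldots,2^b\}\times\cX\to\{-1,1\}$ with the following property. For every $S\subseteq\cX$ of size $k$ and every $\tau:S\to\{-1,1\}$, fewer than $L$ values of $a$ satisfy
\[|\{\x\in S:\omega(a,\x)=\tau(\x)\}|<k/4.\]
\end{lemma}

\subsection{The construction}
Assume that $d\geq 3^8$ and $\delta\geq d^{-1/8}$. In the other cases ordinary halfspaces will suffice. Take $\delta/4$-nets $\cU$ of $\Sph$ and $\cX$ of $B$, each with at most $(9/\delta)^d$ elements, as provided by the usual volume argument. For $\bu\in\Sph$ and $\x\in B$ fix nearest net points $\hat\bu\in\cU$ and $\hat\x\in\cX$. Set
\begin{equation}\label{eq:par}
J=\Big\lfloor\frac{\log_3 d}{8}\Big\rfloor,\qquad b=\Big\lceil\frac{d\log_2(9/\delta)}{J}\Big\rceil.
\end{equation}
Since $|\cU|\leq 2^{bJ}$, we may give the elements $\bu\in\cU$ distinct words $(a_1(\bu),\ldots,a_J(\bu))$ with letters in $\{1,\ldots,2^b\}$. With $\omega$ from Lemma~\ref{lem:table}, define
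\begin{equation}\label{eq:class}
C_\bu=\Big\{\x\in B:\br{\hat\bu,\hat\x}+\delta\sum_{j=1}^J3^{-j}\omega\big(a_j(\hat\bu),\hat\x\big)\geq 0\Big\}.
\end{equation}
Rounding changes the inner product by at most $\delta/2$, and the added term is smaller than $\delta/2$ in absolute value. So $C_\bu$ has the form~\eqref{eq:shift}.

The idea is that a point which the $j$th letter pushes away from the hyperplane cannot be brought back by the later letters. By Lemma~\ref{lem:table}, nearly every letter does this to a quarter of any $k$ given points. One letter has only $b=k/16$ bits, too few to produce all labelings of that quarter.

\begin{proposition}[Upper bound]\label{prop:upper}
There is an absolute constant $c$ such that, for all $d\geq2$ and $\delta\in(0,1)$,
\[V(d,\delta)\leq c\,\frac{d\log(2/\delta)}{\log d}.\]
The bound is achieved by a class having one set of the form~\eqref{eq:shift} for each direction.
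\end{proposition}

\section{The lower bound}\label{sec:lower}
We now consider an arbitrary disambiguation.

\begin{proposition}[Lower bound]\label{prop:lower}
For all $d\geq 2$ and $\delta\in(0,1)$,
\[V(d,\delta)\geq\frac{d}{24\log d}\,\log\frac{1}{\delta+20/\sqrt d}.\]
\end{proposition}

The proof starts with an independent direction and point, and makes them dependent one coordinate at a time. If the VC dimension is small, the probability of the label barely changes while the angle between them becomes small. This contradicts~\eqref{eq:margin}.

Throughout this section $V=V(d,\delta)\leq d$ and $\delta'=\delta+1/\sqrt d$. We assume $\delta+20/\sqrt d<1$, as otherwise there is nothing to prove. In particular, $d>400$. The standard normal distribution function and density are denoted by $\Phi$ and~$\varphi$. The first lemma removes all questions of measurability.

\begin{lemma}[Reduction]\label{lem:reduction}
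There is a Borel function $f:\R^d\times\R^d\to\{0,1\}$ such that
\begin{itemize}
\item[(i)] the functions $f(\bg,\cdot)$, $\bg\in\R^d$, form a finite class of VC dimension at most~$V$;
\item[(ii)] $f(\bg,\y)=1$ whenever $\br{\bg,\y}>\delta'\norm{\bg}\norm{\y}$;
\item[(iii)] $\e f(\G,\bs\eta)\leq 1/2$ for independent standard normal vectors $\G,\bs\eta$.
\end{itemize}
\end{lemma}

\subsection{The transport plan}
Put $m=128d^4$, $\sigma=1/\sqrt d$ and $\rho=\sqrt{1-\sigma^2}$. For $0\leq i\leq d$ let
\[A_i(\z,\y)=(\rho z_1+\sigma y_1,\ldots,\rho z_i+\sigma y_i,\ y_{i+1},\ldots,y_d),\]
which uses only the first $i$ coordinates of~$\z$. Let $\G$, $\bs\eta$ and $\bs\xi^{i,j}$, for $1\leq i\leq d$ and $1\leq j\leq m$, be independent standard normal vectors in~$\R^d$. We write $\xi^i=(\bs\xi^{i,j})_{j\leq m}$ and $\xi=(\xi^i)_{i\leq d}$, and we use abbreviations such as $G_{<i}=(G_1,\ldots,G_{i-1})$.

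The direction $\G$ is transported to a vector $\Z$ in $d$ stages. At stage $i$ the coordinates $Z_{<i}$ are already defined, and we proceed as follows.
\begin{enumerate}
\item Observe the labels of $m$ test points:
\[W_i=\Big(f\big(\G,A_{i-1}(\Z,\bs\xi^{i,j})\big)\Big)_{j\leq m}\in\{0,1\}^m.\]
\item Let $\mathcal H_i$ be the $\sigma$-algebra generated by $(\xi^{\leq i},G_{<i},W_{\leq i})$, and let $F_i$ be the conditional distribution function of $G_i$ given~$\mathcal H_i$. Set
\[Z_i=\Phi^{-1}\big(F_i(G_i)\big).\]
\end{enumerate}

The variable $G_i$ is independent of $(\xi^{\leq i},G_{<i})$, and $W_{\leq i}$ takes finitely many values. By Bayes' formula, $F_i$ therefore has a density $q_i$ with $q_i/\varphi$ bounded, almost surely. It follows that $Z_i$ is standard normal and independent of~$\mathcal H_i$, and that $G_i=F_i^{-1}(\Phi(Z_i))$ a.s. Since $Z_{<i}$ is $\mathcal H_i$-measurable, $\Z$ is a standard normal vector.

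Everything defined up to stage $i$ is a function of $(\G,\xi^{\leq i})$. Hence the conditional laws of $G_i$ and $Z_i$ given $\mathcal H_i$ are unchanged if we also condition on all of $\xi$ and on~$\bs\eta$.

Finally, let $\Y^{(i)}=A_i(\Z,\bs\eta)$. These points lead from $\Y^{(0)}=\bs\eta$, which is independent of~$\G$, to $\Y^{(d)}=\rho\Z+\sigma\bs\eta$.

\begin{example}[One coordinate]\rm
Apply the plan to the rule $f(\bg,\y)=\ind{g_1y_1>0}$. The first stage reveals the sign of $G_1$, and $Z_1$ is independent of this sign. Later labels reveal nothing new, so $Z_i=G_i$ for $i\geq2$. For large $d$ the point $\Y^{(d)}$ is nearly parallel to $\G$, yet its label is a fair coin. The plan thus finds pairs on which this rule violates the margin condition.
\end{example}

\subsection{Properties of the plan}
After stage $i$ the label of $\Y^{(i-1)}$ can be predicted from~$\mathcal H_i$, and the predictor is independent of~$Z_i$. This leads to the first property.

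\begin{lemma}[Stability]\label{lem:stable}
It holds that $|\e f(\G,\Y^{(d)})-\e f(\G,\Y^{(0)})|\leq 1/8$.
\end{lemma}

We measure the cost of stage $i$ by the relative entropy
\[K_i=\int q_i(x)\log\frac{q_i(x)}{\varphi(x)}\,\D x\geq 0.\]
The test points are chosen adaptively, and the VC dimension does not in general bound the information in adaptive queries. Here, however, they depend on earlier labels only through the variables~$Z_i$, each of which is independent of the labels before it. As a result, all stages together obey the bound for a single fixed sample.

\begin{lemma}[Total cost]\label{lem:cost}
It holds that $\sum_{i=1}^d\e K_i\leq 6V\log d$.
\end{lemma}

The last lemma turns a bound on the cost into a bound on the correlation. It remains useful when the cost is large, which is needed for small margins.

\begin{lemma}[Correlation]\label{lem:corr}
Let $X$ have distribution function $F$ and a density $q$ with $q/\varphi$ bounded. Put $Z=\Phi^{-1}(F(X))$ and $K=\int q\log(q/\varphi)$. Then
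\[\e(XZ)\geq\exp\Big(-K+\frac{\e X^2-1}{2}\Big).\]
\end{lemma}

Proposition~\ref{prop:lower} follows from these three lemmas and a second moment estimate.

\section{Consequences}\label{sec:cons}
We first combine the two bounds.

\begin{corollary}[Optimal order]\label{cor:main}
Relation~\eqref{eq:main} holds for every $\delta_0\in(0,1)$. In particular, $V(d,\delta)\asymp d/\log d$ for each fixed $\delta\in(0,1)$. In an infinite-dimensional Hilbert space every $\delta$-disambiguation has infinite VC dimension.
\end{corollary}

The same order holds for the discrete version of the problem, known as Gap Hamming.

\begin{corollary}[Gap Hamming]\label{cor:cube}
Fix $\gamma\in(0,1)$. Consider the functions $h:\{-1,1\}^n\times\{-1,1\}^n\to\{-1,1\}$ such that $h(\x,\y)=\sign\br{\x,\y}$ whenever $|\br{\x,\y}|>\gamma n$. The minimum over such $h$ of the VC dimension of $\{h(\x,\cdot):\x\in\{-1,1\}^n\}$ is of order $n/\log n$ as $n\to\infty$.
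\end{corollary}

Our bounds do not match when $\delta$ tends to~$1$ with~$d$. Proposition~\ref{prop:lower} still gives $V(d,\delta)\geq d(1-\delta)/(48\log d)$ for $1-\delta\geq 40/\sqrt d$, but it says nothing once $1-\delta\leq 20/\sqrt d$.

\section{Relation to other work}\label{sec:relations}
\cite{ahhm} construct a partial class of VC dimension one that has no disambiguation of finite VC dimension. Their example comes from biclique partitions of graphs with a large chromatic number. Corollary~\ref{cor:main} shows that the perceptron's own class also fails to have such a disambiguation.

\cite{hhm} use the Borsuk--Ulam theorem to show that halfspaces with a margin have sign-rank~$d$. Thus a disambiguation by halfspaces in some other feature space needs $d$ features. The VC dimension can be far below the sign-rank, and Proposition~\ref{prop:upper} shows that their linear bound does not extend to it.

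The closest result known to us is due to \cite{bhhlt}. They prove, also by topological means, that the Littlestone dimension of every disambiguation tends to infinity with~$d$. This leaves the VC dimension open, since thresholds on a line already have infinite Littlestone dimension. Conversely, the Littlestone dimension is at least the VC dimension, so Proposition~\ref{prop:lower} gives their conclusion with the rate $d/\log d$.

\cite{cmw} connect the disambiguation problem with the question of whether their spherical dimension is bounded in terms of the VC dimension. That question allows $\delta$ to approach $1$ arbitrarily fast, and we do not resolve it.

The use of a separate one-dimensional transport for each halfspace also appears in \cite{im}, who rely on the duality of \cite{bm}. They choose the transport to extremize a probability, and they do not consider disambiguations. Lemma~\ref{lem:cover} is the perceptron argument of \cite{novikoff}; see \cite{zhang} for covering numbers of this kind. Lemma~\ref{lem:table} is a routine random construction of a list-decodable code.

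The lower bound uses transport in another way, and its tools have separate origins. Coupling one coordinate at a time, at a cost bounded by relative entropy, is the method of \cite{marton} and \cite{talagrand}. Passing a hidden variable through its current posterior distribution function is the posterior matching scheme of \cite{sf}. The identity behind Lemma~\ref{lem:cost} is the conservation law for directed information~\citep{massey}. Lemma~\ref{lem:corr} is a known entropy-power form of Talagrand's inequality; compare \cite{rioul}. We include proofs of the last two facts.

\begin{thebibliography}{99}

\bibitem[Alon et~al.(2021)]{ahhm}
Alon, N., S.~Hanneke, R.~Holzman, and S.~Moran (2021).
\newblock A theory of PAC learnability of partial concept classes.
\newblock In {\em 62nd IEEE Symposium on Foundations of Computer Science}.

\bibitem[Blanchet and Murthy(2019)]{bm}
Blanchet, J. and K.~Murthy (2019).
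\newblock Quantifying distributional model risk via optimal transport.
\newblock {\em Mathematics of Operations Research\/}~{\em 44}, 565--600.

\bibitem[Blondal et~al.(2025)]{bhhlt}
Blondal, A., H.~Hatami, P.~Hatami, C.~Lalov, and S.~Tretiak (2025).
\newblock Borsuk--Ulam and replicable learning of large-margin halfspaces.
\newblock arXiv preprint.

\bibitem[Chornomaz et~al.(2025)]{cmw}
Chornomaz, B., S.~Moran, and T.~Waknine (2025).
\newblock Spherical dimension.
\newblock In {\em 38th Conference on Learning Theory}.

\bibitem[Hatami et~al.(2023)]{hhm}
Hatami, H., K.~Hosseini, and X.~Meng (2023).
\newblock A Borsuk--Ulam lower bound for sign-rank and its applications.
\newblock In {\em 55th ACM Symposium on Theory of Computing}.

\bibitem[Haussler et~al.(1994)]{hlw}
Haussler, D., N.~Littlestone, and M.~K. Warmuth (1994).
\newblock Predicting $\{0,1\}$-functions on randomly drawn points.
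\newblock {\em Information and Computation\/}~{\em 115}, 248--292.

\bibitem[Ivanovs and Mozharovskyi(2021)]{im}
Ivanovs, J. and P.~Mozharovskyi (2021).
\newblock Distributionally robust halfspace depth.
\newblock arXiv:2101.00726, version dated April 30, 2024.

\bibitem[Marton(1986)]{marton}
Marton, K. (1986).
\newblock A simple proof of the blowing-up lemma.
\newblock {\em IEEE Transactions on Information Theory\/}~{\em 32}, 445--446.

\bibitem[Massey and Massey(2005)]{massey}
Massey, J.~L. and P.~C. Massey (2005).
\newblock Conservation of mutual and directed information.
\newblock In {\em IEEE International Symposium on Information Theory}.

\bibitem[Novikoff(1962)]{novikoff}
Novikoff, A. B.~J. (1962).
\newblock On convergence proofs on perceptrons.
\newblock In {\em Symposium on the Mathematical Theory of Automata}, Volume~12, 615--622.

\bibitem[Rioul(2017)]{rioul}
Rioul, O. (2017).
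\newblock Yet another proof of the entropy power inequality.
\newblock {\em IEEE Transactions on Information Theory\/}~{\em 63}, 3595--3599.

\bibitem[Sauer(1972)]{sauer}
Sauer, N. (1972).
\newblock On the density of families of sets.
\newblock {\em Journal of Combinatorial Theory, Series A\/}~{\em 13}, 145--147.

\bibitem[Shayevitz and Feder(2011)]{sf}
Shayevitz, O. and M.~Feder (2011).
\newblock Optimal feedback communication via posterior matching.
\newblock {\em IEEE Transactions on Information Theory\/}~{\em 57}, 1186--1222.

\bibitem[Talagrand(1996)]{talagrand}
Talagrand, M. (1996).
\newblock Transportation cost for Gaussian and other product measures.
\newblock {\em Geometric and Functional Analysis\/}~{\em 6}, 587--600.

\bibitem[Vapnik and Chervonenkis(1971)]{vc}
Vapnik, V.~N. and A.~Ya. Chervonenkis (1971).
\newblock On the uniform convergence of relative frequencies of events to their probabilities.
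\newblock {\em Theory of Probability and its Applications\/}~{\em 16}, 264--280.

\bibitem[Vershynin(2018)]{vershynin}
Vershynin, R. (2018).
\newblock {\em High-Dimensional Probability}.
\newblock Cambridge University Press.

\bibitem[Zhang(2002)]{zhang}
Zhang, T. (2002).
\newblock Covering number bounds of certain regularized linear function classes.
\newblock {\em Journal of Machine Learning Research\/}~{\em 2}, 527--550.

\end{thebibliography}

\clearpage
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}

\begin{center}
{\Large Supplementary Materials}
\end{center}

\section{Proofs for robustified halfspaces}

\begin{proof}[Proof of Proposition~\ref{prop:sandwich}]
Assume (ii). The translates of $\p$ by $\pm\delta\bu$ belong to the Wasserstein ball, and so
\[\underline p_\delta(\bu|\p)\leq\p(\br{\bu,\X}>\delta)\leq\p(C)\leq\p(\br{\bu,\X}\geq-\delta)\leq\overline p_\delta(\bu|\p).\]

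Assume (i), and let $\p$ be the point mass at some $\x\in B$ with $t=|\br{\bu,\x}|>\delta$. A transport of cost at most $\delta$ moves at most the mass $\delta/t<1$ by a distance $t$ or more. If $\br{\bu,\x}=-t$, this gives $\p(C)\leq\overline p_\delta(\bu|\p)<1$, so $\x\notin C$. If $\br{\bu,\x}=t$, it gives $\p(C)\geq\underline p_\delta(\bu|\p)>0$, so $\x\in C$.

Finally, the set in~\eqref{eq:shift} is defined by $\br{\bu,\x}+\Delta_\bu(\x)\geq0$, which implies~(ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:common}]
For every $\bu\in\Sph$ we have $\br{\bu,T(\bu)}\geq1-\delta>0$, so $T(B)$ spans~$\R^d$. Choose $d$ points of $B$ with linearly independent images. A linear function can take any prescribed signs on these images, and hence the points are shattered. Taking preimages does not increase the VC dimension, which gives the opposite inequality.
\end{proof}

\section{Proofs for the upper bound}

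\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $\cT$ consist of all sums of $\lfloor1/\epsilon^2\rfloor$ terms from $\{\bs0\}\cup\{\pm\epsilon\x:\x\in S\}$. Given $\bu$, start from $\bv=\bs0$. While some $\x\in S$ has $|\br{\bu-\bv,\x}|>\epsilon$, add $\epsilon\sign(\br{\bu-\bv,\x})\,\x$ to~$\bv$. Each step lowers $\norm{\bu-\bv}^2$ by more than $2\epsilon^2-\epsilon^2=\epsilon^2$. The initial value is~$1$, so the procedure stops at an element of~$\cT$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:table}]
Take the entries $\omega(a,\x)$ to be independent fair signs. For fixed $S,\tau,a$, the displayed event has probability at most $e^{-k/8}$ by Hoeffding's inequality. These events are independent for different~$a$. There are at most $(2|\cX|)^k$ pairs $(S,\tau)$, and at most $2^{bL}$ choices of $L$ distinct values of~$a$. Since $2^b<e^{k/16}$, the property fails with probability at most
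\[(2|\cX|)^k\,2^{bL}e^{-kL/8}<(2|\cX|)^ke^{-kL/16}\leq1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
If $\delta<d^{-1/8}$, then $d\leq8d\log(2/\delta)/\log d$, and the choice $\Delta_\bu=0$ suffices. After increasing~$c$, the same choice covers all $d$ below any given absolute constant. We may therefore assume that $d$ is large and $\delta\geq d^{-1/8}$.

Let $k=16b$. By~\eqref{eq:par} we have $k\asymp d\log(2/\delta)/\log d$ with absolute constants. It is enough to show that the class~\eqref{eq:class} shatters no set of size~$k$. Membership depends only on $\hat\bu$ and $\hat\x$, so we fix $S\subseteq\cX$ with $|S|=k$ and count the traces $C_\bu\cap S$ for $\bu\in\cU$.

Apply Lemma~\ref{lem:cover} with $\epsilon=\delta3^{-J}/2$, and assign to each $\bu\in\cU$ one approximating vector in~$\cT$. Fix $\bv\in\cT$ and consider a direction $\bu$ assigned to it, with word $(a_1,\ldots,a_J)$. For $\x\in S$ and $0\leq j\leq J$ put
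\[t_j(\x)=\br{\bv,\x}+\delta\sum_{l=1}^j3^{-l}\omega(a_l,\x).\]
This function depends only on $\bv,a_1,\ldots,a_j$. The expression compared with zero in~\eqref{eq:class} differs from $t_j(\x)$ by at most
\begin{equation}\label{eq:tail}
\epsilon+\delta\sum_{l=j+1}^J3^{-l}=\frac{\delta3^{-j}}{2}.
\end{equation}

Say that $\x$ is \emph{settled} at level $j\geq1$ if $\omega(a_j,\x)=\sign t_{j-1}(\x)$. In this case $|t_j(\x)|\geq\delta3^{-j}$, and~\eqref{eq:tail} shows that $\x\in C_\bu$ iff $t_j(\x)>0$. Thus $\bv,a_1,\ldots,a_j$ determine both the points settled at level $j$ and their labels.

Call the letter $a_j$ \emph{exceptional} if fewer than $k/4$ points are settled at level~$j$. Given $\bv,a_1,\ldots,a_{j-1}$, Lemma~\ref{lem:table} with $\tau=\sign t_{j-1}$ shows that at most $L$ letters are exceptional. We distinguish two kinds of words.
\begin{itemize}
\item At most $L^J$ words have only exceptional letters. Each names at most one direction, and so yields at most one trace.
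\item For any other word, let $j$ be the position of its first letter that is not exceptional. There are at most $L^{j-1}2^b$ possibilities for $(a_1,\ldots,a_j)$. Each fixes the labels of at least $k/4$ points, and so is compatible with at most $2^{3k/4}$ traces.
\end{itemize}
Summing over $j$ and $\bv$, and using $b=k/16$, we bound the number of traces by
\[|\cT|\,(J+1)L^J\,2^{13k/16}.\]

Now $\epsilon\geq d^{-1/4}/2$ and $k=O(d)$, so that $\log|\cT|\leq4\sqrt d\log(2k+1)=O(\sqrt d\log d)$. Also $L=O(d\log d)$ and $J=O(\log d)$, so that $\log((J+1)L^J)=O(\log^2d)$. All constants here are absolute, and $k$ is at least a constant multiple of $d/\log d$. Hence $|\cT|(J+1)L^J<2^{3k/16}$ for large~$d$. There are then fewer than $2^k$ traces, and $S$ is not shattered.
\end{proof}

\section{Proofs for the lower bound}
We use two classical facts about a class of VC dimension at most~$V$ on a finite set.
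\begin{itemize}
\item[F1] It has at most $(M+1)^V$ traces on any $M$ points~\citep{sauer}.
\item[F2] There is a deterministic prediction rule with the following property~\citep{hlw}. For every law on the set and every member of the class, the rule, given $m$ independent points and their labels, errs on a further independent point with probability at most $2V/(m+1)$.
\end{itemize}
Both apply to the class in Lemma~\ref{lem:reduction}, whose members are constant on the cells of a finite Borel partition of~$\R^d$.

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Let $\cC$ be a $\delta$-disambiguation of VC dimension~$V$. Take a finite $1/\sqrt d$-net $S$ of $\Sph$ and a Borel map $\pi:\R^d\to S$ with $\norm{\pi(\y)-\y/\norm{\y}}\leq1/\sqrt d$ for $\y\neq\bs0$. Order the finitely many traces of $\cC$ on~$S$. For $\bg\neq\bs0$ let $S_\bg$ be the first trace satisfying~\eqref{eq:margin} on $S$ with $\bu=\bg/\norm{\bg}$, and let $S_{\bs0}$ be any trace.

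The function $f(\bg,\y)=\ind{\pi(\y)\in S_\bg}$ is Borel and satisfies (i) and (ii). It also vanishes when $\br{\bg,\y}<-\delta'\norm{\bg}\norm{\y}$. Therefore $1-f(\bg,-\y)$ satisfies (i) and (ii) as well. The expectations in (iii) of these two functions add up to~$1$, so one of them satisfies~(iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Let $p_i=\e f(\G,\Y^{(i)})$ and fix $1\leq i\leq d$. Conditionally on $(\G,\xi^{<i})$, the function $f(\G,\cdot)$ is fixed, while the $m$ test points of stage $i$ and the point $\Y^{(i-1)}$ are independent and identically distributed. Let $\hat f$ be the label that the rule in F2 predicts for $\Y^{(i-1)}$ from these test points and~$W_i$. Then $\hat f$ is determined by $\mathcal H_i$ and~$\bs\eta$, and
\[\e\big(f(\G,\Y^{(i-1)})-\hat f\big)^2\leq 2V/m.\]

Consider the likelihood ratio
\[r(z,y)=\frac{\varphi((y-\rho z)/\sigma)}{\sigma\varphi(y)}.\]
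Gaussian integration gives
\[\int r(z,y)\varphi(z)\,\D z=1,\qquad\iint r(z,y)^2\varphi(z)\varphi(y)\,\D z\,\D y=\frac{1}{1-\rho^2}=d.\]
The points $\Y^{(i-1)}$ and $\Y^{(i)}$ differ only in coordinate~$i$, which equals $\eta_i$ and $\rho Z_i+\sigma\eta_i$, respectively. Integrating over $\eta_i$ first, we obtain
\[p_i-p_{i-1}=\e\big[f(\G,\Y^{(i-1)})\,(r(Z_i,\eta_i)-1)\big].\]
The variable $Z_i$ is standard normal and independent of $(\mathcal H_i,\bs\eta)$. Hence $\e[\hat f\,(r(Z_i,\eta_i)-1)]=0$ and $\e(r(Z_i,\eta_i)-1)^2=d-1$. Subtract $\hat f$ from the label and apply the Cauchy--Schwarz inequality to get
\[|p_i-p_{i-1}|\leq\sqrt{\frac{2Vd}{m}}\leq\frac{1}{8d},\]
where we used $V\leq d$ and $m=128d^4$. Summing over $i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Write $H$ for Shannon entropy and $I$ for mutual information, both always taken conditionally on~$\xi$. All terms below are finite, because $W=(W_1,\ldots,W_d)$ takes finitely many values. For any random vector $\bs T\in\R^d$ the chain rule gives
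\[H(W_{\leq i}|T_{\leq i})-H(W_{<i}|T_{<i})=H(W_i|W_{<i},T_{<i})-I(W_{\leq i};T_i|T_{<i}).\]
Summing over $i$, we find
\begin{equation}\label{eq:conservation}
H(W|\bs T)+\sum_{i=1}^dI(W_{\leq i};T_i|T_{<i})=\sum_{i=1}^dH(W_i|W_{<i},T_{<i}).
\end{equation}

Recall that $Z_l=\Phi^{-1}(F_l(G_l))$ and $G_l=F_l^{-1}(\Phi(Z_l))$ a.s., where $F_l$ is determined by $(\xi,G_{<l},W_{\leq l})$. By induction on $l<i$, the triples $(\xi,W_{<i},G_{<i})$ and $(\xi,W_{<i},Z_{<i})$ determine each other almost surely. So the right side of~\eqref{eq:conservation} is the same for $\bs T=\G$ and for $\bs T=\Z$.

Take $\bs T=\G$. Then $H(W|\G)=0$, since $W$ is a function of $(\G,\xi)$. The conditional density of $G_i$ is $\varphi$ given $(\xi,G_{<i})$, and it is $q_i$ given $(\xi,G_{<i},W_{\leq i})$. Thus the $i$th mutual information equals $\e K_i$.

Take $\bs T=\Z$. Now every mutual information vanishes, since $Z_i$ is independent of $(\xi,Z_{<i},W_{\leq i})$. Comparing the two cases yields
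\[\sum_{i=1}^d\e K_i=H(W|\Z).\]
The pair $(\xi,\Z)$ determines all $md$ test points, and $W$ lists the values of the single function $f(\G,\cdot)$ at them. By F1,
\[H(W|\Z)\leq V\log(128d^5+1)\leq6V\log d,\]
where the last step uses $d>400$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
The variable $Z$ is standard normal. For each $x$, the events $\{X>x\}$ and $\{Z>\Phi^{-1}(F(x))\}$ coincide almost surely. Therefore $\e(Z\ind{X>x})=\varphi(\Phi^{-1}(F(x)))$, with $\varphi(\pm\infty)=0$. Write $X=\int(\ind{X>x}-\ind{0>x})\,\D x$. Since $\e|XZ|<\infty$ and $\e Z=0$, Fubini's theorem and then Jensen's inequality give
\[\e(XZ)=\int\varphi\big(\Phi^{-1}(F(x))\big)\,\D x\geq\e\frac{\varphi(Z)}{q(X)}\geq\exp\big(\e\log\varphi(Z)-\e\log q(X)\big).\]
Finally, $\e\log q(X)=K+\e\log\varphi(X)$ and $\e\log\varphi(Z)-\e\log\varphi(X)=(\e X^2-1)/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
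Let $\Y=\Y^{(d)}=\rho\Z+\sigma\bs\eta$, which is a standard normal vector. By Lemma~\ref{lem:reduction}(iii) and Lemma~\ref{lem:stable}, the event $E=\{f(\G,\Y)=0\}$ has probability at least~$3/8$. On this event Lemma~\ref{lem:reduction}(ii) gives
\begin{equation}\label{eq:onE}
\frac{\br{\G,\Y}}{d}\leq\delta'\,\frac{\norm{\G}^2+\norm{\Y}^2}{2d}.
\end{equation}

Put $c_i=\e(G_iZ_i|\mathcal H_i)$ and $s_i=\e(G_i^2|\mathcal H_i)$, and denote averages over $i$ by a bar. Apply Lemma~\ref{lem:corr} conditionally on each~$\mathcal H_i$. By convexity of the exponential and $\bar K\geq0$,
\begin{equation}\label{eq:cbar}
\bar c\geq\exp\Big(-\bar K+\frac{\bar s-1}{2}\Big)\geq e^{-\bar K}-\frac{|\bar s-1|}{2}.
\end{equation}
Collect the fluctuations in
\[R=\Big|\frac{\br{\G,\Z}}{d}-\bar c\Big|+\frac{|\br{\G,\bs\eta}|}{d}+\frac{|\bar s-1|}{2}+\Big|\frac{\norm{\G}^2+\norm{\Y}^2}{2d}-1\Big|.\]
As $\rho,\sigma,\delta'\leq1$, inequalities~\eqref{eq:onE} and~\eqref{eq:cbar} imply
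\begin{equation}\label{eq:key}
\delta'\geq\rho e^{-\bar K}-R\qquad\text{a.s.\ on }E.
\end{equation}

We bound the $L^2$ norms of the four terms of~$R$.
\begin{itemize}
\item The variables $G_iZ_i-c_i$ are martingale differences with second moments at most $(\e G_i^4\,\e Z_i^4)^{1/2}=3$. The first term thus has norm at most $\sqrt{3/d}$.
\item The second term has norm $1/\sqrt d$.
\item The variables $G_i^2-s_i$ are martingale differences with second moments at most $\mathrm{Var}(G_i^2)=2$. Moreover, $\norm{\G}^2/d-1$ has norm $\sqrt{2/d}$. So $\bar s-1$ has norm at most $2\sqrt{2/d}$, and the third term has norm at most $\sqrt{2/d}$.
\item The fourth term has norm at most $\sqrt{2/d}$, since both $\G$ and $\Y$ are standard normal.
\end{itemize}
Hence $\e R^2\leq36/d$. Markov's inequality and Lemma~\ref{lem:cost} now give
\[\p\Big(R>\frac{18}{\sqrt d}\Big)\leq\frac19,\qquad\p\Big(\bar K>\frac{24V\log d}{d}\Big)\leq\frac14.\]
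Since $1/9+1/4<3/8$, with positive probability $E$ occurs and neither of these two events does. From~\eqref{eq:key} and $\rho\geq1-1/\sqrt d$ we conclude that
\[\delta+\frac{20}{\sqrt d}\geq d^{-24V/d}.\]
Taking logarithms proves the claim.
\end{proof}

\section{Proofs of the consequences}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The upper bound follows from Proposition~\ref{prop:upper} and $V(d,\delta)\leq d$. For the lower bound put $\delta_*=\max(\delta,d^{-1/4})$. When $d$ is large in terms of~$\delta_0$, we have $\delta_*\leq\delta_0$ and $1+20d^{-1/4}\leq\delta_0^{-1/2}$. Then
\[\delta+20/\sqrt d\leq\delta_*(1+20d^{-1/4})\leq\sqrt{\delta_*},\]
and Proposition~\ref{prop:lower} yields
\[V(d,\delta)\geq\frac{d}{48\log d}\min\Big\{\log\frac1\delta,\ \frac{\log d}{4}\Big\}.\]
For $\delta\leq\delta_0$ the quantities $\log(1/\delta)$ and $\log(2/\delta)$ are comparable. The finitely many remaining dimensions are covered by $V(d,\delta)\geq1$.

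A $\delta$-disambiguation in a Hilbert space restricts to one in every finite-dimensional subspace, which proves the last statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
For the upper bound, scale the cube by $1/\sqrt n$ and restrict the class from Proposition~\ref{prop:upper}, taken with $d=n$ and $\delta=\gamma$.

For the lower bound, let $\bs a_1,\ldots,\bs a_n$ be independent standard normal vectors in $\R^d$, and put $\psi(\x)=(\sign\br{\bs a_l,\x})_{l\leq n}$. For non-zero $\x,\y$ at angle~$\theta$, each coordinate of $\psi(\x)$ differs from that of $\psi(\y)$ with probability $\theta/\pi$. The sets $\{\bs a:\sign\br{\bs a,\x}\neq\sign\br{\bs a,\y}\}$ are symmetric differences of two halfspaces, so they form a class of VC dimension~$O(d)$. For such a class, the expected maximal deviation between empirical frequencies and probabilities is $O(\sqrt{d/n})$; see \citet[Thm.~8.3.23]{vershynin}.

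Take $d=\lfloor c'(1-\gamma)^2n\rfloor$ with a small absolute constant $c'>0$. Then there is a realization of $\psi$ such that
\[\Big|\frac{\br{\psi(\x),\psi(\y)}}{n}-\Big(1-\frac{2\theta}{\pi}\Big)\Big|\leq\frac{1-\gamma}{4}\qquad\text{for all non-zero }\x,\y.\]
Let $\delta=\cos(\pi(1-\gamma)/4)$, and take $\bu\in\Sph$ and $\x\in B$. If $\br{\bu,\x}>\delta$, then $\br{\psi(\bu),\psi(\x)}>\gamma n$. Likewise, $\br{\bu,\x}<-\delta$ implies $\br{\psi(\bu),\psi(\x)}<-\gamma n$. For any admissible~$h$, the sets $\{\x\in B:h(\psi(\bu),\psi(\x))=1\}$ therefore form a $\delta$-disambiguation. Its VC dimension is at most that of the class $\{h(\x,\cdot)\}$, and Corollary~\ref{cor:main} completes the proof.
\end{proof}

\end{document}
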